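\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainobstruction}{Obstruction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\GramSpec}{GramSpec}
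\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Gram spectra of simplices in arbitrary colourings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain showed that a measurable subset of $\bR^d$ of positive upper density
contains congruent copies of all large dilates of any simplex of dimension less
than $d$. We remove the measurability hypothesis. For any finite colouring of
$\bR^d$, a single colour class contains a congruent copy of every simplex of
dimension less than $d$ whose altitudes are large enough. Over each such simplex
of dimension $d-1$, the same class contains $d$-simplices of all volumes, which
strengthens a theorem of Graham. The class also contains all $m$-dimensional
rectangular boxes with long sides if $d\geq 2m$, and $m$-dimensional boxes of all
large volumes if $d\geq m+1$. The last statement answers a question of Kova\v{c}.
We show that long edges cannot take the place of large altitudes. The proof rests
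on a directional expansion theorem for actions of $K^d$, where $K$ is a countable
field, and on a polynomial identity for chords of a circle.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gram spectra and Bourgain's theorem}

For points $v_0,\ldots,v_k$ of $\bR^d$, put $\mathbf v=(v_0,\ldots,v_k)$ and let
$A_{\mathbf v}$ be the $d\times k$ matrix with columns $v_j-v_0$. The \emph{Gram
matrix} $A_{\mathbf v}^TA_{\mathbf v}$ determines $\mathbf v$ up to congruence.
We call $\mathbf v$ a \emph{$k$-simplex} when this matrix is positive definite.
The \emph{Gram spectrum} of a set $E\subseteq\bR^d$ is
\[
        \GramSpec_k(E)=\{A_{\mathbf v}^TA_{\mathbf v}:\mathbf v\in E^{k+1}\}.
\]
The basic result about it is due to Bourgain \cite{Bourgain}. The case $k=1$ was
also proved by Furstenberg, Katznelson and Weiss \cite{FKW} and by Falconer and
Marstrand \cite{FM}.

\begin{theorem}[Bourgain]\label{thm:bourgain}
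Let $1\leq k<d$, and let $E\subseteq\bR^d$ be a measurable set of positive upper
density. If $G$ is a positive definite $k\times k$ matrix, then
$\lambda^2G\in\GramSpec_k(E)$ for all sufficiently large $\lambda$.
\end{theorem}

Thus, if $\bR^d$ is divided into finitely many \emph{measurable} colour classes,
one of them contains all large dilates of every such simplex. The problem studied
here is whether this remains true for arbitrary colour classes.

Questions of this kind have been difficult even for pairs of points. By
Theorem~\ref{thm:bourgain}, a measurable finite colouring of the plane has a
monochromatic pair at odd distance. For arbitrary colourings this was proved
almost forty years later, by Davies \cite{DaviesOdd}. Kova\v{c} \cite{Kovac}
discusses the role of measurability in the subject. He shows that, for
$d\geq m+1$, some class of any measurable finite colouring of $\bR^d$ contains
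$m$-dimensional rectangular boxes of all large volumes
\cite[Theorem 5(b)]{Kovac}, and he leaves open whether measurability is needed.

The known theorems on simplices in arbitrary colourings give up either the
dimension or the shape. Frankl and R\"odl \cite{FR} find a monochromatic congruent
copy of any simplex, in a dimension that grows with the number of colours. Graham
\cite{Graham} keeps the dimension fixed and prescribes the volume of a
$d$-simplex. Bj\"orklund, Fish and Sanadhya \cite{BFS} prescribe all the
characteristic coefficients of $A_{\mathbf v}$ except the trace. Here we
prescribe the whole Gram matrix.

\subsection{Large sets and main results}

For any set $E\subseteq\bR^d$, define
\[
        d^*(E)=\inf_{\Phi}\ \max_{x\in\bR^d}\frac{|E\cap(\Phi+x)|}{|\Phi|},
\]
where $\Phi$ ranges over the non-empty finite subsets of $\bR^d$. This is the
upper Banach density of $E$ in the \emph{discrete} group $\bR^d$. We call $E$
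\emph{large} if $d^*(E)>0$. Every finite colouring of $\bR^d$ has a large colour
class, and every measurable set of positive upper density is large; see
Lemma~\ref{lem:large}. All the results below therefore hold simultaneously for one
class of any finite colouring.

If $\mathbf v$ is a $k$-simplex and $1\leq j\leq k$, let $h_j(\mathbf v)$ be the
distance from $v_j$ to the affine span of $v_0,\ldots,v_{j-1}$. We call these
numbers the \emph{altitudes} of $\mathbf v$, and write $h(\mathbf v)$ for the
smallest of them.

\begin{maintheorem}\label{thm:A}
Let $d\geq2$, and let $E\subseteq\bR^d$ be large. There is $L>0$ such that $E$
contains a congruent copy of every $k$-simplex $\mathbf v$ with $1\leq k<d$ and
$h(\mathbf v)\geq L$. In particular, $\GramSpec_k(E)$ contains every symmetric
$k\times k$ matrix whose eigenvalues are all at least $L^2$.
\end{maintheorem}

This extends Theorem~\ref{thm:bourgain} to non-measurable sets, in the same range
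of dimensions. Moreover, the threshold does not depend on the shape of the
simplex. We deduce Theorem~\ref{thm:A} from the following statement, which also
contains Graham's theorem for $d\geq2$.

\begin{maintheorem}\label{thm:B}
Let $d\geq2$, and let $E\subseteq\bR^d$ be large. There is $L>0$ with the
following property. For every $(d-1)$-simplex $\mathbf v$ with
$h(\mathbf v)\geq L$ and every $V>0$, the set $E$ contains the vertices of a
$d$-simplex of volume $V$ that has a facet congruent to $\mathbf v$.
\end{maintheorem}

In the plane, for example, one colour class contains a triangle with any
prescribed area and any prescribed base of length at least $L$.

Our third result concerns configurations that are not simplices.

\begin{maintheorem}\label{thm:C}
Let $m\geq1$, and let $E\subseteq\bR^d$ be large.
\begin{enumerate}
\item[(i)] If $d\geq2m$, there is $L>0$ such that $E$ contains a congruent copy of
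the vertex set of every $m$-dimensional rectangular box with all sides at least
$L$.
\item[(ii)] If $d\geq m+1$, there is $V_0>0$ such that, for each $V\geq V_0$, the
set $E$ contains the vertices of an $m$-dimensional rectangular box of volume $V$.
\end{enumerate}
\end{maintheorem}

For measurable sets and dilates of a fixed box, part (i) is a theorem of Lyall and
Magyar \cite{LM}. It now follows that one class of any finite colouring of $\bR^4$
contains squares of all large sizes. Part (ii) answers Kova\v{c}'s question.

\begin{remark}
We do not treat the critical dimensions, namely $k=d$ in Theorem~\ref{thm:A} and
$d=m$ in Theorem~\ref{thm:C}(ii).
\end{remark}

\subsection{Relation to the Hadwiger--Nelson problem}

The closest earlier work is the recent preprint \cite{OpenAI}, which shows that
the plane has no proper $5$-colouring. A main step there is a transfer from
arbitrary colourings to measurable ones. One forms an invariant random colouring
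of the algebraic points of the plane. One then proves that a rotation invariant
probability measure on the discontinuous characters of this group must be Haar
measure. Subsequent work on several forbidden distances, on three-space, and on
independent sets includes \cite{DaviesMeas,KKV,LiSu}. To our knowledge these
papers concern pairs of points. We claim no priority for the case $k=1$ of
Theorem~\ref{thm:A}, and we note that Theorem~\ref{thm:C}(ii) needs only this
two-point information.

The idea of splitting off the continuous characters is taken from \cite{OpenAI}.
Our Proposition~\ref{prop:dichotomy} extends the rigidity theorem just described.
We need it over fields containing arbitrary real numbers, and we give a short
direct proof. No result of these preprints is used below.

\subsection{The altitude obstruction}

The hypothesis on altitudes in Theorem~\ref{thm:A} cannot be replaced by a lower
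bound on the edge lengths.

\begin{mainobstruction}\label{obs}
For each $d\geq2$, some finite measurable colouring of $\bR^d$ has no
monochromatic isosceles triangle whose apex is at distance $1/4$ from its base,
however long the base may be.
\end{mainobstruction}

Rescaling this colouring also shows that $L$ cannot be bounded in terms of $d$ and
the number of colours.

\subsection{Ideas of the proof}

One step adapts the haystack argument of \cite{BFS}, which builds on \cite{BF}. There the colouring
is restricted to a countable group adapted to the target. The last vertex is then
allowed to slide along a line on which the prescribed invariants are constant. The
line is chosen from a \emph{haystack}, an infinite family of directions in general
position. Only characters of finite order can be trivial on many of these
directions. Apart from that obstruction, some direction expands a given set to
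almost full measure.

A Gram matrix is constant when a vertex moves on a circle, and a circle contains
no lines. The algebraic step of our proof overcomes this. We work in $K^d$, where
$K$ is a countable field closed under square roots of positive elements. Two
applications of the Cauchy--Schwarz inequality bound a rotation invariant
correlation by its values at products of two chord lengths. For the chords of one
rotation, these products are polynomials in the cosine of half its angle. That
cosine is a free parameter in $K$, so we obtain a polynomial average along a line.

The haystack argument now applies, with continuous characters in the place of
characters of finite order. It shows that the discontinuous part of a rotation
invariant spectral measure is discontinuous on every line. The polynomial average
of that part therefore vanishes. For $d\geq3$ we cannot average over all
rotations, because $\SO_d(K)$ is not amenable. Instead we average over one
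coordinate plane after another. This produces an invariant measure in which the
set expands along every convergent sequence of distinct points.

Expansion lets us replace the vertices of a simplex, one at a time, by translates
of a function that varies continuously. We finish by averaging over circles, in
the spirit of \cite{Bourgain,FKW}. For boxes we compare circles with Gaussians, as
Durcik and Kova\v{c} \cite{DK} do in the measurable setting.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Countable fields and continuous characters}

Let $d\geq2$. Throughout, $K$ is a countable subfield of $\bR$ that contains the
square roots of its positive elements, and $\Lambda=K^d$. Every countable set of
reals lies in such a field. Lengths of vectors in $\Lambda$ belong to $K$, so the
Gram--Schmidt process can be carried out in $\Lambda$. Applying it to rational
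matrices shows that $\SO_d(K)$ is dense in $\SO_d(\bR)$.

Limits and continuity on $\Lambda$ always refer to the Euclidean topology. On the
other hand, $\wh\Lambda$ denotes the compact group of \emph{all} homomorphisms
$\chi:\Lambda\to S^1$. Measures are finite, positive and Borel. For a measure
$\sigma$ on $\wh\Lambda$ we put $\wh\sigma(z)=\int\chi(z)\,d\sigma(\chi)$. A
rotation $g\in\SO_d(K)$ acts on $\wh\Lambda$ by $(g\chi)(z)=\chi(g^{-1}z)$, so
that $\wh{g\sigma}(z)=\wh\sigma(g^{-1}z)$.

For a $K$-subspace $W$ of $\Lambda$, with closure $\overline W$ in $\bR^d$, let
\[
        \Cont(W)=\{\chi\in\wh\Lambda:\chi|_W\text{ is continuous}\}.
\]
A continuous character of $W$ is uniformly continuous, and so equals
$z\mapsto e^{i\xi\cdot z}$ for a unique $\xi\in\overline W$. Hence $\Cont(W)$ is
an $F_\sigma$ set. If $W\cap W'=\{0\}$, the two projections of $W\oplus W'$ are
continuous, and therefore
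\begin{equation}\label{eq:intersection}
        \Cont(W)\cap\Cont(W')=\Cont(W\oplus W').
\end{equation}

\begin{lemma}\label{lem:bochner}
A measure $\sigma$ on $\wh\Lambda$ is carried by $\Cont(W)$ if and only if
$\wh\sigma|_W$ is continuous at $0$. In that case there is a measure
$\widetilde\sigma$ on $\overline W$ with
\[
        \wh\sigma(z)=\int e^{i\xi\cdot z}\,d\widetilde\sigma(\xi)\quad(z\in W),
        \qquad
        \widetilde\sigma(\{0\})=\sigma(\{\chi:\chi|_W=1\}).
\]
\end{lemma}

\begin{proof}
One implication follows from dominated convergence. Conversely, a positive
definite function that is continuous at $0$ is uniformly continuous. Thus
$\wh\sigma|_W$ extends to $\overline W$, and Bochner's theorem provides
$\widetilde\sigma$. The images of $\sigma$ and $\widetilde\sigma$ in $\wh W$ have
the same Fourier transform, so they coincide.
\end{proof}

Suppose that $\Lambda$ acts on a probability space $(X,\mu)$ and preserves $\mu$.
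We write $\pi$ for the unitary representation on $L^2(\mu)$ given by
$\pi(z)1_B=1_{z.B}$. The \emph{spectral measure} $\sigma_f$ of $f\in L^2(\mu)$ is
defined by $\wh{\sigma_f}(z)=\langle\pi(z)f,f\rangle$. Its mass at the trivial
character is at least $|\int f\,d\mu|^2$. We call $f$ a \emph{continuous vector}
if $\|\pi(z)f-f\|\to0$ as $z\to0$. By Lemma~\ref{lem:bochner}, the continuous
vectors form the spectral subspace associated with $\Cont(\Lambda)$.

\subsection{A local mean and polynomial averages}

We need a way of averaging arbitrary bounded functions over $K\cap[0,1)$. The
construction goes back to Banach \cite{Banach}. Choose an invariant mean
$\mathsf m$ on the abelian group $K/\bZ$. For bounded $\psi:K\to\bC$, put
\[
        \bA_x\psi(x)=\mathsf m\bigl(x\mapsto\psi(\{x\})\bigr),
\]
where $\{x\}\in[0,1)$ is the fractional part. This is a positive linear functional
with $\bA_x1=1$. In particular $|\bA_x\psi|^2\leq\bA_x|\psi|^2$.

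By invariance, $\mathsf m$ gives each arc $[j/N,(j+1)/N)$ the mass $1/N$, so it
gives an arc of length $t$ mass at most $t$. For $h\in K$, we have
$\{x\}+h=\{x+h\}$ outside an arc of length at most $|h|$. Hence
\begin{equation}\label{eq:mean}
        |\bA_x\psi(x+h)-\bA_x\psi(x)|\leq2|h|\,\|\psi\|_\infty .
\end{equation}

The next lemma is a local form of Weyl's theorem, proved by van der Corput's
method.

\begin{lemma}\label{lem:weyl}
Let $e\in\Lambda\setminus\{0\}$, and let $\tau$ be a probability measure on
$\wh\Lambda$ with $\tau(\Cont(Ke))=0$. Then
\[
        \bA_x\,\wh\tau(P(x)e)=0
\]
for every non-constant polynomial $P\in K[x]$.
\end{lemma}

\begin{proof}
We use induction on the degree. First let $P(x)=cx+c_0$ with $c\neq0$. By the
Riesz representation theorem, there is $v\in L^2(\tau)$ such that
\[
        \langle v,w\rangle=\bA_x\int\chi(P(x)e)\,\overline{w(\chi)}\,d\tau(\chi),
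        \qquad w\in L^2(\tau).
\]
By \eqref{eq:mean}, the function $\chi\mapsto(\chi(che)-1)v(\chi)$ has norm at
most $2|h|$. Thus the Fourier transform of $|v|^2\tau$, restricted to $Ke$, is
continuous at $0$. By Lemma~\ref{lem:bochner}, the measure $|v|^2\tau$ is carried
by the null set $\Cont(Ke)$. So $v=0$, and we take $w=1$.

Now let $\deg P\geq2$. Choose distinct $h_1,\ldots,h_N\in K\cap[0,1/N]$. The
Cauchy--Schwarz inequality in $L^2(\tau)$ gives
\[
        \Bigl|\frac1N\sum_{j=1}^N\wh\tau(P(x+h_j)e)\Bigr|^2
        \leq\frac1{N^2}\sum_{j,l=1}^N
        \wh\tau\bigl((P(x+h_j)-P(x+h_l))e\bigr).
\]
For $j\neq l$, the polynomial on the right has degree $\deg P-1\geq1$. By
induction, the mean of the right-hand side is $1/N$. Together with
\eqref{eq:mean}, this yields $|\bA_x\wh\tau(P(x)e)|\leq N^{-1/2}+2/N$. Let
$N\to\infty$.
\end{proof}

\subsection{Large sets and the correspondence principle}\label{sec:corr}

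\begin{lemma}\label{lem:large}
In any colouring of $\bR^d$ with $r$ colours, some class $C$ has
$d^*(C)\geq1/r$. Every measurable set of positive upper density is large.
\end{lemma}

\begin{proof}
Suppose that $d^*(C_j)<1/r$ for each class $C_j$. Then there are uniform measures
$\lambda_j$ on finite sets such that $\lambda_j(C_j-x)<1/r$ for all $x$. The
probability measure $\lambda_1*\cdots*\lambda_r$ gives each class mass less than
$1/r$, which is absurd.

Now let $E$ be measurable and $\Phi$ finite. The average of
$|E\cap(\Phi+x)|/|\Phi|$ over $x$ in a cube of side $R$ differs from the density
of $E$ in that cube by $O_\Phi(1/R)$. So $d^*(E)$ is at least the upper density of
$E$.
\end{proof}

Fix a large set $E$. Identify subsets of $\Lambda$ with points of the compact
space $\{0,1\}^\Lambda$, and let $X$ be the closure of
\[
        \bigl\{g\bigl((E-x)\cap\Lambda\bigr):x\in\bR^d,\ g\in\SO_d(K)\bigr\}.
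\]
Both $\Lambda$ and $\SO_d(K)$ act on $X$, by $z.\omega=\omega+z$ and
$g.\omega=g\omega$. Put
\[
        B=\{\omega\in X:0\in\omega\}.
\]
Then $z.B=\{\omega\in X:z\in\omega\}$ and $g.(z.B)=(gz).B$. The notation $X$ and
$B$ is kept for the rest of the paper. The following is a version of Furstenberg's
correspondence principle.

\begin{lemma}\label{lem:corr}
With this notation, the following statements hold.
\begin{enumerate}
\item[(i)] If $z_0,\ldots,z_k\in\Lambda$ and
$z_0.B\cap\cdots\cap z_k.B\neq\emptyset$, then $E$ contains a congruent copy of
$(z_0,\ldots,z_k)$.
\item[(ii)] Some $\Lambda$-invariant probability measure $\mu$ on $X$ satisfies
$\mu(B)\geq d^*(E)$.
\item[(iii)] Let $\mu$ be a $\Lambda$-invariant probability measure, and let
$(\Psi_N)$ be a F\o lner sequence in an abelian subgroup $U$ of $\SO_d(K)$. Any
weak$^*$ limit point $\mu'$ of $|\Psi_N|^{-1}\sum_{g\in\Psi_N}g\mu$ is invariant
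under $\Lambda$ and $U$, and $\mu'(B)=\mu(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intersection in (i) is open, so it contains some $g((E-x)\cap\Lambda)$. Then
$x+g^{-1}z_j\in E$ for all $j$.

For (ii), take a F\o lner sequence $(\Phi_N)$ in $\Lambda$. Choose $x_N$ with
$|E\cap(\Phi_N+x_N)|\geq d^*(E)|\Phi_N|$. Average the point masses at
$(E-x_N-z)\cap\Lambda$ over $z\in\Phi_N$, and pass to a limit point. It is
invariant, and it has the stated property because $B$ is clopen.

For (iii), each $g\mu$ is $\Lambda$-invariant since $g$ normalizes $\Lambda$, and
$(g\mu)(B)=\mu(B)$ since $g.B=B$. Invariance under $U$ follows from the F\o lner
property.
\end{proof}

\section{The algebraic chord model}\label{sec:chord}

\subsection{Products of chords}

A \emph{coordinate plane} is a subspace $\Pi$ of $\Lambda$ spanned by two of the
standard vectors $e_1,\ldots,e_d$. We write $z_\Pi$ for the orthogonal projection
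of $z$ to $\Pi$. Let $U_\Pi<\SO_d(K)$ be the group of rotations that fix the
orthogonal complement of $\Pi$ pointwise. It is infinite and abelian. It acts
transitively on the vectors of any given length in $\Pi$, and on the lines through
$0$ in $\Pi$.

Let $x\in K\cap[0,1)$, and put $\theta=\arccos x$. Since
$\sin\theta=\sqrt{1-x^2}\in K$, the rotation $R_x$ of $\Pi$ through the angle
$2\theta$ belongs to $U_\Pi$, and $\sin(a\theta)\in K$ for all $a\in\bZ$. For
$z\in\Lambda$ and $a,b\in\bZ$, the chord $R_x^az-R_x^bz$ lies in $\Pi$, and
\begin{equation}\label{eq:chord}
        |R_x^az-R_x^bz|=2|z_\Pi|\,|\sin((a-b)\theta)| .
\end{equation}
A single sine is not a polynomial in $x$, but a product of two is. Let $T_n$ be
the Chebyshev polynomial defined by $T_n(\cos\theta)=\cos(n\theta)$. Then
\begin{equation}\label{eq:cheb}
        4\sin(a\theta)\sin(b\theta)=P_{a,b}(x),
        \qquad P_{a,b}=2T_{|a-b|}-2T_{|a+b|}\in\bZ[x].
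\end{equation}
If $ab\neq0$, then $P_{a,b}$ has degree $|a|+|b|$, and so it is not constant.

\subsection{A bound for invariant measures}

In the next inequality the left-hand side does not depend on $x$. This leaves us
free to average over $x$ later.

\begin{lemma}\label{lem:chord}
Let $\tau$ be a $U_\Pi$-invariant probability measure on $\wh\Lambda$, and let
$e\in\Pi$ be a unit vector. For all $z\in\Lambda$, $N\in\bN$ and
$x\in K\cap[0,1)$,
\[
        |\wh\tau(z)|^4\leq\frac1{N^4}\sum_{a,b,a',b'=1}^N
        \wh\tau\bigl(|z_\Pi|\,P_{a-b,\,a'-b'}(x)\,e\bigr).
\]
\end{lemma}

\begin{proof}
Put $\varphi(t)=\wh\tau(te)$ for $t\in K$. By invariance, $\varphi$ is even, hence
real, and $\wh\tau(\zeta)=\varphi(|\zeta|)$ for $\zeta\in\Pi$. Let $y\in\Lambda$.
Invariance, the Cauchy--Schwarz inequality and \eqref{eq:chord} give
\begin{equation}\label{eq:CS}
        |\wh\tau(y)|^2
        =\Bigl|\int\frac1N\sum_{a=1}^N\chi(R_x^ay)\,d\tau(\chi)\Bigr|^2
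        \leq\frac1{N^2}\sum_{a,b=1}^N
        \varphi\bigl(2|y_\Pi|\sin((a-b)\theta)\bigr).
\end{equation}
Write $t_{ab}=2|z_\Pi|\sin((a-b)\theta)$. Take $y=z$, square, and apply the
Cauchy--Schwarz inequality to the sum. We obtain
\[
        |\wh\tau(z)|^4\leq\frac1{N^2}\sum_{a,b=1}^N\varphi(t_{ab})^2 .
\]
Now bound each term by \eqref{eq:CS} with $y=t_{ab}e$. Since $\varphi$ is even,
the result follows from \eqref{eq:cheb}.
\end{proof}

\section{Directional expansion}\label{sec:expansion}

We return to the space $X$ and the set $B$ of Section~\ref{sec:corr}. Our aim is
the following theorem.

\begin{theorem}[Directional expansion]\label{thm:expansion}
There are a $\Lambda$-invariant probability measure $\mu$ on $X$ and a continuous
vector $F\in L^2(\mu)$ such that
\[
        0\leq F\leq1,\qquad\int F\,d\mu=\mu(B)\geq d^*(E),
\]
and such that the following holds. If $z_1,z_2,\ldots$ are distinct points of
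$\Lambda$ converging to $z\in\Lambda$, then
\[
        1_{z_i.B}\longrightarrow\pi(z)F\qquad\text{weakly in }L^2(\mu).
\]
\end{theorem}

In particular, the union of the sets $z_i.B$ covers $\{\pi(z)F>0\}$ up to a null
set. The points $z_i$ may be taken on an arbitrarily short arc of a circle.

\subsection{The planar dichotomy}

The part of a rotation invariant measure that is not continuous on the plane makes
no contribution to correlations.

\begin{proposition}\label{prop:dichotomy}
Let $\Pi$ be a coordinate plane, and let $\sigma$ be a $U_\Pi$-invariant measure
on $\wh\Lambda$. Let $\tau$ be the restriction of $\sigma$ to the complement of
$\Cont(\Pi)$. Then $\wh\tau(z)=0$ for all $z\in\Lambda$ with $z_\Pi\neq0$.
\end{proposition}

\begin{proof}
The measure $\tau$ is $U_\Pi$-invariant. We may assume that it is non-zero, and
normalize it to have mass one.

Identify $\Pi$ with $K^2$, and consider the haystack of vectors $u_t=(t,1)$,
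$t\in\bZ$. Any two of them form a basis of $\Pi$. By \eqref{eq:intersection}, the
sets
\[
        \Cont(Ku_t)\setminus\Cont(\Pi),\qquad t\in\bZ,
\]
are pairwise disjoint. They all have the same measure, because $U_\Pi$ is
transitive on lines. Hence they are null. For the unit vector $e=u_0$, we conclude
that $\tau(\Cont(Ke))=0$.

Let $z_\Pi\neq0$, and apply $\bA_x$ to the inequality of Lemma~\ref{lem:chord}. If
$a\neq b$ and $a'\neq b'$, then $|z_\Pi|P_{a-b,a'-b'}$ is a non-constant
polynomial over $K$. The corresponding term has mean zero by
Lemma~\ref{lem:weyl}. There are at most $2N^3$ other terms, each equal to $1$.
Therefore $|\wh\tau(z)|^4\leq2/N$ for every $N$.
\end{proof}

We record a consequence for sets. Let
\[
        J(u)=\frac1{2\pi}\int_0^{2\pi}e^{iu\cos\theta}\,d\theta
\]
be the Bessel function of order zero. It is real and continuous, with
$|J|\leq J(0)=1$, and it tends to $0$ at infinity.

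\begin{lemma}\label{lem:radial}
Let $\mu$ be a probability measure on $X$ that is invariant under $\Lambda$ and
$U_\Pi$, and let $D\subseteq X$ be a $U_\Pi$-invariant Borel set. There is a
measure $\nu$ on $[0,\infty)$, of mass at most one, such that
$\nu(\{0\})\geq\mu(D)^2$ and
\[
        \mu(D\cap y.D)=\int J(|y|\rho)\,d\nu(\rho),
        \qquad y\in\Pi\setminus\{0\}.
\]
\end{lemma}

\begin{proof}
The spectral measure of $1_D$ is $U_\Pi$-invariant. By
Proposition~\ref{prop:dichotomy}, only its restriction to $\Cont(\Pi)$ contributes
to $\mu(D\cap y.D)$. Lemma~\ref{lem:bochner} represents this restriction by a
measure on $\overline\Pi$, with mass at least $\mu(D)^2$ at the origin. The
Fourier transform of that measure is continuous on $\overline\Pi$ and radial on
$\Pi$, hence radial. Let $\nu$ be the image of the measure under
$\xi\mapsto|\xi|$.
\end{proof}

\subsection{Proof of the directional expansion theorem}

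For $1\leq l<d$, let $\Pi_l$ be the plane spanned by $e_l$ and $e_{l+1}$. For
$0\leq l\leq d$, let $W_l$ be the span of $e_1,\ldots,e_l$. Given
$S\subseteq\{1,\ldots,d\}$, we call a measure $\beta$ on $\wh\Lambda$
\emph{$S$-flat} if $\wh\beta(z)=0$ whenever $z$ has a non-zero coordinate with
index in $S$.

Let $\mu$ be a $\Lambda$-invariant probability measure on $X$, and write
$\sigma(\mu)$ for the spectral measure of $1_B$. Its Fourier transform is
$z\mapsto\mu(B\cap z.B)$. Thus $\mu\mapsto\sigma(\mu)$ is affine and weak$^*$
continuous, and it commutes with rotations.

Suppose that $\sigma(\mu)=\alpha+\beta$ is a sum of two measures. Average $\mu$,
$\alpha$ and $\beta$ along a F\o lner sequence in $U_{\Pi_l}$, and pass to a
subsequence along which all three averages converge. We call this
\emph{averaging in $\Pi_l$}. The limits $\mu'$, $\alpha'$ and $\beta'$ are
$U_{\Pi_l}$-invariant, and they satisfy $\sigma(\mu')=\alpha'+\beta'$ and
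$\mu'(B)=\mu(B)$.

\begin{lemma}\label{lem:averaging}
Averaging in $\Pi_l$ has the following properties.
\begin{enumerate}
\item[(i)] If $W$ is a $U_{\Pi_l}$-invariant subspace and $\alpha$ is carried by
$\Cont(W)$, then so is $\alpha'$.
\item[(ii)] If $\beta$ is $S$-flat and $S$ meets $\{l,l+1\}$, then $\beta'$ is
$(S\cup\{l,l+1\})$-flat.
\end{enumerate}
\end{lemma}

\begin{proof}
Rotations preserve length, so the supremum of $|\wh\alpha(z)-\wh\alpha(0)|$ over
$z\in W$ with $|z|\leq\eta$ does not increase under averaging. Hence (i) follows
from Lemma~\ref{lem:bochner}.

For (ii), let $z$ have a non-zero coordinate with index in $S\cup\{l,l+1\}$. If
this index is not $l$ or $l+1$, then $\wh\beta(g^{-1}z)=0$ for all
$g\in U_{\Pi_l}$. Otherwise $z_{\Pi_l}\neq0$. Fix $j\in S\cap\{l,l+1\}$. The
$j$-th coordinate of $g^{-1}z$ vanishes for at most two $g$, so
$\wh\beta(g^{-1}z)=0$ for all other $g$. The F\o lner sets have sizes tending to
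infinity, and therefore $\wh{\beta'}(z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Start with the measure $\mu$ of Lemma~\ref{lem:corr}(ii), and with
$\alpha=\sigma(\mu)$ and $\beta=0$. We perform steps $l=1,\ldots,d-1$. After step
$l$, we will have a decomposition $\sigma(\mu)=\alpha+\beta$ in which
\begin{equation}\label{eq:induction}
        \alpha\text{ is carried by }\Cont(W_{l+1}),
        \qquad\beta\text{ is }\{l,l+1\}\text{-flat}.
\end{equation}
Before step $l$, the measure $\alpha$ is carried by $\Cont(W_{l-1})$ and $\beta$
is $\{l\}$-flat. This is trivial for $l=1$, and it follows from the previous step
otherwise. Average in $\Pi_l$. By Lemma~\ref{lem:averaging}, the measure $\alpha'$
is carried by $\Cont(W_{l-1})$ and $\beta'$ is $\{l,l+1\}$-flat. Write
$\alpha'=\alpha''+\tau$, where $\alpha''$ is the restriction of $\alpha'$ to
$\Cont(\Pi_l)$. By \eqref{eq:intersection}, the measure $\alpha''$ is carried by
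$\Cont(W_{l+1})$. By Proposition~\ref{prop:dichotomy}, the measure $\tau$ is
$\{l,l+1\}$-flat. So \eqref{eq:induction} holds for $\mu'$, $\alpha''$ and
$\beta'+\tau$.

After step $d-1$, the measure $\alpha$ is carried by $\Cont(\Lambda)$ and $\beta$
is $\{d-1,d\}$-flat. We now average in $\Pi_{d-2},\ldots,\Pi_1$, in this order. By
Lemma~\ref{lem:averaging}, the measure $\alpha$ is still carried by
$\Cont(\Lambda)$, and $\beta$ becomes $\{1,\ldots,d\}$-flat. That is,
$\wh\beta(z)=0$ for all $z\neq0$, so $\beta$ is a multiple of Haar measure. Let
$\mu$ be the measure on $X$ obtained at the end. It satisfies $\mu(B)\geq d^*(E)$.

We check that $\beta(\Cont(\Lambda))=0$. The restriction of $\beta$ to
$\Cont(\Lambda)$ has a continuous Fourier transform. By Plancherel's theorem, this
transform is also square summable over $\Lambda$. Evaluating it along distinct
points tending to $0$, we see that it vanishes at $0$, as claimed.

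Let $F$ be the orthogonal projection of $1_B$ onto the continuous vectors, and put
$w=1_B-F$. By the previous paragraph, $\sigma_F=\alpha$ and $\sigma_w=\beta$.
Constants are continuous vectors, so $\int F\,d\mu=\mu(B)$. Composing $F$ with the
nearest point map $\bC\to[0,1]$, which is $1$-Lipschitz, gives a continuous vector
that is at least as close to $1_B$. Hence $0\leq F\leq1$.

Finally, let $z_i\to z$ be distinct. Then $\pi(z_i)F\to\pi(z)F$ in norm. The
vectors $\pi(z_i)w$ have equal norms and are pairwise orthogonal, because
$\wh\beta$ vanishes off $0$. So they tend weakly to $0$.
\end{proof}

\section{The dynamical Gram-spectrum theorems}\label{sec:dynamical}

\subsection{Statement of the dynamical theorems}

Let $\mathbf v$ be a $(d-1)$-simplex with vertices in $\Lambda$, and let $a\in K$
be positive. We denote by $\cF(\mathbf v,a)$ the set of tuples
$(z_0,\ldots,z_d)\in\Lambda^{d+1}$ such that $(z_0,\ldots,z_{d-1})$ is congruent
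to $\mathbf v$ and $z_d$ is at distance $a$ from the affine span of
$z_0,\ldots,z_{d-1}$.

\begin{theorem}\label{thm:dyn-simplex}
Let $\mu$ be the measure of Theorem~\ref{thm:expansion}. There is $L>0$ such that,
whenever $\mathbf v$ and $a$ are as above and $h(\mathbf v)\geq L$, some tuple in
$\cF(\mathbf v,a)$ satisfies
\[
        \mu(z_0.B\cap\cdots\cap z_d.B)>0 .
\]
\end{theorem}

For $y_1,\ldots,y_l\in\Lambda$, put
\[
        B(y_1,\ldots,y_l)=\bigcap_{S\subseteq\{1,\ldots,l\}}
        \Bigl(\sum_{j\in S}y_j\Bigr).B .
\]

\begin{theorem}\label{thm:dyn-box}
Let $\Pi^1,\ldots,\Pi^m$ be mutually orthogonal coordinate planes. Let $\mu$ be a
probability measure on $X$ that is invariant under $\Lambda$ and under each
$U_{\Pi^j}$. As $y_j\in\Pi^j$ and $\min_j|y_j|\to\infty$, the quantity
$\mu(B(y_1,\ldots,y_m))$ converges to a limit that is at least $\mu(B)^{2^m}$.
\end{theorem}

\subsection{Moving one vertex at a time}

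Let $\mu$ and $F$ be given by Theorem~\ref{thm:expansion}. The map
$z\mapsto\pi(z)F$ is uniformly continuous. It therefore extends to a continuous
map $z\mapsto F_z$ from $\bR^d$ to $L^2(\mu)$, and $0\leq F_z\leq1$.

\begin{lemma}\label{lem:replace}
Suppose that $\mu(z_0.B\cap\cdots\cap z_d.B)=0$ for all tuples in
$\cF(\mathbf v,a)$. Then $\int F_{z_0}\cdots F_{z_d}\,d\mu=0$ for all these
tuples.
\end{lemma}

\begin{proof}
Let $\mathbf z\in\cF(\mathbf v,a)$ and $0\leq j\leq d$. We first find tuples
$\mathbf z^{(i)}\in\cF(\mathbf v,a)$ converging to $\mathbf z$ such that
$z^{(i)}_l=z_l$ for $l<j$ and the points $z_j^{(i)}$ are distinct.

If $j=0$, translate the whole tuple by $e_1/i$. If $j=d$, add $(z_1-z_0)/i$ to the
last point only. Now let $1\leq j\leq d-1$. The affine span of
$z_0,\ldots,z_{j-1}$ has dimension at most $d-2$. Let $p\in\Lambda$ be the foot of
the perpendicular from $z_j$ to it, and let $b_1=(z_j-p)/|z_j-p|$. Choose a unit
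vector $b_2\in\Lambda$ orthogonal both to $b_1$ and to that affine span. Rotate
the whole tuple about $p$, in the plane of $b_1$ and $b_2$, through the angle
$\arccos(1-1/i)$. These isometries preserve $\Lambda$, fix $z_0,\ldots,z_{j-1}$
and move $z_j$ to distinct points.

We now show, by downward induction on $j=d,d-1,\ldots,-1$, that
\begin{equation}\label{eq:mixed}
        \int\prod_{l\leq j}1_{z_l.B}\prod_{l>j}F_{z_l}\,d\mu=0
        \qquad\text{for all }\mathbf z\in\cF(\mathbf v,a).
\end{equation}
For $j=d$ this is the hypothesis. Assume it for some $j\geq0$, and apply it to
$\mathbf z^{(i)}$. The factors with $l<j$ do not depend on $i$. The product of the
factors with $l>j$ converges in $L^2(\mu)$. The $j$-th factor converges weakly to
$F_{z_j}$, by Theorem~\ref{thm:expansion}. In the limit we obtain \eqref{eq:mixed}
for $j-1$. The case $j=-1$ is the assertion of the lemma.
\end{proof}

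\subsection{Proof of the theorem for simplices}

Let $\bar F$ be the conditional expectation of $F$ on the $\Lambda$-invariant
sets. Then $0\leq\bar F\leq1$. The spectral measure of $F-\bar F$ is carried by
$\Cont(\Lambda)$ and has no atom at the trivial character. By
Lemma~\ref{lem:bochner}, it corresponds to a measure $\alpha$ on
$\bR^d\setminus\{0\}$. For every probability measure $\kappa$ on $\bR^d$ we then
have
\begin{equation}\label{eq:spectral}
        \Bigl\|\int(F_z-\bar F)\,d\kappa(z)\Bigr\|^2
        =\int\Bigl|\int e^{i\xi\cdot z}\,d\kappa(z)\Bigr|^2d\alpha(\xi).
\end{equation}

Let $dg$ be the Haar probability measure on $\SO_d(\bR)$, and let $\pr_P$ denote
the orthogonal projection to a two-dimensional subspace $P$ of $\bR^d$. The
quantity
\[
        \varepsilon(h)
        =\Bigl(\iint J\bigl(h\,|\pr_{gP}\xi|\bigr)^2\,d\alpha(\xi)\,dg\Bigr)^{1/2}
\]
does not depend on $P$. If $\xi\neq0$, then $\pr_{gP}\xi\neq0$ for almost every
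$g$. By dominated convergence, $\varepsilon(h)\to0$ as $h\to\infty$. Choose $L$ so
that
\begin{equation}\label{eq:L}
        \varepsilon(h)<\frac{\mu(B)^{d+1}}{d}\qquad\text{for all }h\geq L.
\end{equation}

Let $h(\mathbf v)\geq L$, and suppose that the conclusion of
Theorem~\ref{thm:dyn-simplex} fails for $\mathbf v$ and $a$. We may assume that
$v_0=0$. Let $H$ be the real span of $v_1,\ldots,v_{d-1}$, and let $n\in\Lambda$
be a unit normal to $H$. By Lemma~\ref{lem:replace},
\begin{equation}\label{eq:zero}
        \int F_{gv_0}\cdots F_{gv_{d-1}}\,F_{g(an+y)}\,d\mu=0
\end{equation}
for all $g\in\SO_d(K)$ and $y\in H\cap\Lambda$. By continuity, the same holds for
all $g\in\SO_d(\bR)$ and $y\in H$.

We first let the last vertex slide in its hyperplane. Distinct lines through the
origin are disjoint in $\bR^d\setminus\{0\}$, so only countably many of them have
positive $\alpha$-measure; this is the argument of Pugh and Shub \cite{PS}. Hence
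$\alpha(\bR gn)=0$ for almost every $g$. Fix such a $g$, and average over $y$ with
respect to a Gaussian measure on $H$ whose width tends to infinity. For the
corresponding averages of $F_{g(an+y)}-\bar F$, the right-hand side of
\eqref{eq:spectral} tends to $\alpha(\bR gn)=0$. So \eqref{eq:zero} remains true
when $F_{g(an+y)}$ is replaced by $\bar F$.

For $0\leq j\leq d-1$, put
\[
        I_j=\iint F_{gv_0}\cdots F_{gv_j}\,\bar F^{\,d-j}\,d\mu\,dg .
\]
We have just shown that $I_{d-1}=0$. On the other hand, Jensen's inequality gives
\[
        I_0=\int F\bar F^{\,d}\,d\mu=\int\bar F^{\,d+1}\,d\mu\geq\mu(B)^{d+1}.
\]
For $1\leq j\leq d-1$, we have
\[
        I_j-I_{j-1}=\iint F_{gv_0}\cdots F_{gv_{j-1}}\,(F_{gv_j}-\bar F)\,
        \bar F^{\,d-j}\,d\mu\,dg .
\]
Choose a two-dimensional subspace $P$ that is orthogonal to $v_1,\ldots,v_{j-1}$
and contains the component of $v_j$ orthogonal to them. Replace $g$ by $gR$, and
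average over the rotations $R$ of $P$. The points $gv_0,\ldots,gv_{j-1}$ stay
fixed, while $gRv_j$ runs over a circle of radius $h_j(\mathbf v)$ parallel to
$gP$. All factors other than $F_{gv_j}-\bar F$ are bounded by $1$. So
\eqref{eq:spectral} and the Cauchy--Schwarz inequality give
\[
        |I_j-I_{j-1}|\leq\varepsilon(h_j(\mathbf v)).
\]
Summing over $j$ and using \eqref{eq:L}, we get $|I_{d-1}-I_0|<\mu(B)^{d+1}$. This
contradiction proves Theorem~\ref{thm:dyn-simplex}. \qed

\subsection{Proof of the theorem for boxes}

Let $\cJ$ be the class of functions on $(0,\infty)$ of the form
\[
        \varphi(r)=\int J(r\rho)\,d\nu(\rho),
\]
where $\nu$ is a measure on $[0,\infty)$ of mass at most one. Since $J$ is
continuous and vanishes at infinity, $\cJ$ is uniformly equicontinuous in the
variable $\log r$. By weak$^*$ compactness, it is also closed under pointwise
limits of sequences.

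For $l\leq m$ and non-zero $y_j\in\Pi^j$, rotation invariance allows us to write
\[
        \mu(B(y_1,\ldots,y_l))=\Phi_l(|y_1|,\ldots,|y_l|),\qquad\Phi_0=\mu(B).
\]
Let $D$ be the set obtained from $B(y_1,\ldots,y_l)$ by omitting $y_j$ from the
list. Then $D$ is $U_{\Pi^j}$-invariant, and $B(y_1,\ldots,y_l)=D\cap y_j.D$. By
Lemma~\ref{lem:radial}, the function $\Phi_l$ agrees in each variable with a
member of $\cJ$. Hence it extends continuously to $(0,\infty)^l$, and the
extension belongs to $\cJ$ in each variable.

Let $\kappa$ be a rotation invariant probability measure on $\bR^2\setminus\{0\}$,
and write $\wh\kappa(\rho)$ for its Fourier transform at frequencies of length
$\rho$. For $\varphi\in\cJ$ as above,
\begin{equation}\label{eq:slot}
        \int\varphi(|y|)\,d\kappa(y)=\int\wh\kappa(\rho)\,d\nu(\rho).
\end{equation}
Given $m$ such measures, put
\[
        \Phi[\kappa_1,\ldots,\kappa_m]
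        =\int\Phi_m(|y_1|,\ldots,|y_m|)\,d\kappa_1(y_1)\cdots d\kappa_m(y_m).
\]
Let $s_r$ be the uniform measure on the circle of radius $r$, and let $\gamma_r$
be the Gaussian measure with $\wh\gamma_r(\rho)=e^{-r^2\rho^2}$. Then
$\Phi_m(r_1,\ldots,r_m)=\Phi[s_{r_1},\ldots,s_{r_m}]$. We compare this with
\[
        \Gamma(r_1,\ldots,r_m)=\Phi[\gamma_{r_1},\ldots,\gamma_{r_m}].
\]

By \eqref{eq:slot}, the function $\Gamma$ is non-increasing in each variable. It
therefore has a limit $\Gamma_\infty$ as $\min_jr_j\to\infty$. By \eqref{eq:slot}
and the bound on $\nu(\{0\})$ in Lemma~\ref{lem:radial},
\[
        \int\Phi_l(r_1,\ldots,r_{l-1},|y|)\,d\gamma_r(y)
        \geq\Phi_{l-1}(r_1,\ldots,r_{l-1})^2 .
\]
This holds first for positive $r_1,\ldots,r_{l-1}\in K$, and then for all positive
reals by continuity. Induction on $l$ and Jensen's inequality now give
$\Gamma_\infty\geq\mu(B)^{2^m}$.

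It remains to show that $\Phi_m$ also tends to $\Gamma_\infty$. The following
estimates are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:gauss}
For $0<\epsilon\leq1/2$ and $r>0$, let $\kappa_r=s_r*\gamma_{\epsilon r}$. There
are numbers $\eta_\epsilon$ and $C_\epsilon\geq1$, independent of $r$, such that
$\eta_\epsilon\to0$ as $\epsilon\to0$ and
\[
        |\wh s_r-\wh\kappa_r|\leq\eta_\epsilon,\qquad
        |\wh\kappa_r-\wh\gamma_r|\leq5\,(\wh\gamma_{\epsilon r}-\wh\gamma_r),
        \qquad
        \kappa_r\leq C_\epsilon\gamma_r .
\]
\end{lemma}

Fix $\epsilon$. Replace $s_{r_j}$ by $\kappa_{r_j}$, one variable at a time. By
\eqref{eq:slot} and the first estimate,
\[
        \bigl|\Phi_m(r_1,\ldots,r_m)-\Phi[\kappa_{r_1},\ldots,\kappa_{r_m}]\bigr|
        \leq m\eta_\epsilon .
\]
Next replace $\kappa_{r_j}$ by $\gamma_{r_j}$, again one variable at a time.
Consider the $j$-th replacement, with the other variables held fixed. By the
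second estimate, the integral in $y_j$ changes by at most five times
\[
        \int\Phi_m(|y_1|,\ldots,|y_m|)\,d(\gamma_{\epsilon r_j}-\gamma_{r_j})(y_j).
\]
This is a non-negative function of the other variables, by \eqref{eq:slot}. Each
of them is integrated against $\kappa_{r_i}$ or $\gamma_{r_i}$, and both measures
are at most $C_\epsilon\gamma_{r_i}$. So the $j$-th replacement changes the total
by at most
\[
        5C_\epsilon^{m-1}\bigl(\Gamma(r_1,\ldots,\epsilon r_j,\ldots,r_m)
        -\Gamma(r_1,\ldots,r_m)\bigr),
\]
which tends to $0$ as $\min_ir_i\to\infty$. We conclude that
$\limsup|\Phi_m-\Gamma_\infty|\leq m\eta_\epsilon$. Letting $\epsilon\to0$ proves
Theorem~\ref{thm:dyn-box}. \qed

\section{Proofs of the main theorems}

The thresholds in Section~\ref{sec:dynamical} depend on the field $K$. We
therefore argue by contradiction, and choose $K$ after a sequence of missing
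configurations has been fixed.

\subsection{The theorems on simplices}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that no $L$ works. Then there are $(d-1)$-simplices $\mathbf v^{(i)}$,
with $h(\mathbf v^{(i)})\to\infty$, and numbers $a_i>0$ such that $E$ contains no
$d$-simplex of height $a_i$ over a facet congruent to $\mathbf v^{(i)}$. Choose
$K$ to contain all the $a_i$ and all coordinates of all the $\mathbf v^{(i)}$. For
large $i$, Theorem~\ref{thm:dyn-simplex} provides a tuple in
$\cF(\mathbf v^{(i)},a_i)$ with $z_0.B\cap\cdots\cap z_d.B\neq\emptyset$. By
Lemma~\ref{lem:corr}(i), the set $E$ contains a congruent copy of this tuple,
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $L$ from Theorem~\ref{thm:B}, and let $\mathbf v$ be a $k$-simplex with $k<d$
and $h(\mathbf v)\geq L$. Choose $d-1-k$ orthonormal vectors $b$ orthogonal to its
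affine span, and append the points $v_0+Lb$. The result is a $(d-1)$-simplex whose
altitudes are all at least $L$. By Theorem~\ref{thm:B}, the set $E$ contains a
congruent copy of it, and hence of $\mathbf v$.

For the last assertion, write the given matrix as $A_{\mathbf v}^TA_{\mathbf v}$.
Each altitude $h_j(\mathbf v)$ equals $|A_{\mathbf v}c|$ for some vector $c$ with
$c_j=1$. If all eigenvalues are at least $L^2$, then
$|A_{\mathbf v}c|\geq L|c|\geq L$.
\end{proof}

\subsection{The theorem on boxes}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) Suppose that $E$ misses a sequence of boxes whose shortest sides tend to
infinity. Choose $K$ to contain all their side lengths. Let $\Pi^j$ be spanned by
$e_{2j-1}$ and $e_{2j}$. The groups $U_{\Pi^j}$ generate an abelian group. By
Lemma~\ref{lem:corr}(ii) and (iii), there is a measure $\mu$ as in
Theorem~\ref{thm:dyn-box} with $\mu(B)>0$. Hence $B(r_1e_2,\ldots,r_me_{2m})$ is
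non-empty whenever the numbers $r_j\in K$ are all large. This contradicts
Lemma~\ref{lem:corr}(i).

(ii) Suppose that $E$ misses the volumes $V_i\to\infty$, and choose $K$ to contain
them. Let $\Pi$ be spanned by $e_m$ and $e_{m+1}$. By Lemma~\ref{lem:corr}, there
is a probability measure $\mu$, invariant under $\Lambda$ and $U_\Pi$, with
$\mu(B)>0$. Apply Poincar\'e's recurrence theorem along $e_1,\ldots,e_{m-1}$ in
turn. It gives positive integers $a_1,\ldots,a_{m-1}$ such that
\[
        D=B(a_1e_1,\ldots,a_{m-1}e_{m-1})
\]
has positive measure; for $m=1$ we take $D=B$. The set $D$ is $U_\Pi$-invariant.
Put $r_i=V_i/(a_1\cdots a_{m-1})\in K$. By Lemma~\ref{lem:radial} and dominated
convergence,
\[
        \mu(D\cap(r_ie_m).D)\longrightarrow\nu(\{0\})\geq\mu(D)^2>0 .
\]
By Lemma~\ref{lem:corr}(i), for large $i$ the set $E$ contains the vertices of a
box with sides $a_1,\ldots,a_{m-1},r_i$. This box has volume $V_i$, which is a
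contradiction.
\end{proof}

\section{The altitude obstruction}

\begin{proof}[Proof of Obstruction~\ref{obs}]
Fix an integer $N>4\sqrt d$. Divide $\bR^d/\bZ^d$ into $N^d$ half-open cubes of
side $1/N$, and colour each point of $\bR^d$ by the cube containing its image. If
$p$, $q$ and $u$ have the same colour, then each coordinate of $2u-p-q$ is within
$2/N$ of an integer. So this vector is at distance at most $2\sqrt d/N<1/2$ from
$\bZ^d$.

Suppose that $u$ is the apex of an isosceles triangle with base $pq$ and height
$1/4$. Then $|2u-p-q|=1/2$. A vector of length $1/2$ is at distance at least $1/2$
from every point of $\bZ^d$. Hence the triangle is not monochromatic.
\end{proof}

\appendix

\section{Gaussian calculations}\label{app}

Here we prove Lemma~\ref{lem:gauss}. With $u=r\rho$, we have
\[
        \wh s_r=J(u),\qquad
        \wh\kappa_r=J(u)e^{-\epsilon^2u^2},\qquad
        \wh\gamma_{\epsilon r}=e^{-\epsilon^2u^2},\qquad
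        \wh\gamma_r=e^{-u^2}.
\]
The first estimate holds with
\[
        \eta_\epsilon=\sup_{u\geq0}|J(u)|\bigl(1-e^{-\epsilon^2u^2}\bigr).
\]
This tends to $0$ with $\epsilon$, because $J$ is bounded and vanishes at
infinity.

For the second estimate, the definition of $J$ gives
$0\leq1-J(u)\leq\min(2,u^2/4)$. We also have $1-e^{-t}\geq\frac12\min(1,t)$ for
$t\geq0$. Since $1-\epsilon^2\geq3/4$, it follows that
\[
        1-J(u)\leq2\min(1,3u^2/4)\leq4\bigl(1-e^{-(1-\epsilon^2)u^2}\bigr).
\]
Therefore
\[
        |\wh\kappa_r-\wh\gamma_r|
        \leq(1-J(u))e^{-\epsilon^2u^2}+\bigl(e^{-\epsilon^2u^2}-e^{-u^2}\bigr)
        \leq5\bigl(e^{-\epsilon^2u^2}-e^{-u^2}\bigr).
\]

Finally, $\gamma_r$ has density $(4\pi r^2)^{-1}e^{-|y|^2/(4r^2)}$. Put $t=|y|/r$.
Every point of the circle of radius $r$ is at distance at least $r|t-1|$ from $y$.
So the ratio of the densities of $\kappa_r$ and $\gamma_r$ at $y$ is at most
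\[
        \epsilon^{-2}\exp\Bigl(\frac{t^2}4-\frac{(t-1)^2}{4\epsilon^2}\Bigr).
\]
As $\epsilon<1$, this is bounded in $t$, which gives the third estimate. \qed

\end{document}
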